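\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\Rb}{\bar R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem{prop}[thm]{Proposition}
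\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{subsection}

\title{Characteristic numbers and Iwasawa theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show, over an arbitrary number field and away from finitely many primes, that characteristic numbers of a compact arithmetic manifold give the elementary divisors of the sum of the first several even $K$-groups of the ring of integers. For totally real fields these groups include quotients of the Iwasawa modules in Greenberg's conjecture. The proof constructs Kolyvagin derivatives of the fundamental class, with no Euler system, and identifies their characteristic numbers with determinants of Galois cohomology.
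\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Wake and Wang-Erickson \cite{WWE} showed that the singularity of the ordinary eigencurve at an Eisenstein point is governed by two unramified Iwasawa modules of a cyclotomic field. The even one, which Greenberg conjectured to be finite, is the obstruction to the Gorenstein property. Their work is part of a program of Sharifi \cite{Sha} and Fukaya, Kato and Sharifi \cite{FKS}, which aims to read the structure of class groups, and not only their size, from the topology of arithmetic quotients. That program relies on cyclotomic units and their analogues, as does Kolyvagin's determination of the structure of the class groups of real abelian fields \cite{Kol}. Over a general number field the corresponding elements are conjectural \cite{Rub}.

We give a topological description of this kind over every number field $F$. The role of the cyclotomic units is played by the fundamental class $[M]$ of the compact locally symmetric space of a division algebra over $F$. Borel \cite{Bo77} used this class to prove that the values of $\zeta_F$ at negative integers are rational multiples of regulators. No Euler system containing $[M]$ is known. We show that it nevertheless has Kolyvagin derivatives, which are homology classes of $S$-arithmetic groups.

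The main theorem evaluates the characteristic numbers of all these derivatives. Up to a single constant, they are products of determinants formed from the Galois cohomology of the modules $\Z/p^N(i)$. This determines the elementary divisors of the sum of the groups $H^2(\cO_F[1/p],\Z_p(i))$, which are the twisted coinvariants of the unramified Iwasawa module of $F(\mu_{p^\infty})$.

We state the consequences in \S\ref{subsec:results}, describe the derivatives in \S\ref{subsec:intro-der}, and state the main theorem in \S\ref{subsec:intro-det}.

\subsection{Setup}
\label{subsec:setup}

Let $F$ be a number field with $r_1$ real and $r_2$ complex places. For $i \ge 2$, the rank $d_i$ of $K_{2i-1}(\cO_F)$ is $r_2$ if $i$ is even and $r_1+r_2$ if $i$ is odd. Fix an integer $n \ge 2$ and a prime $p$ such that
\begin{itemize}[leftmargin=2em]
\item $d_n>0$, that is, $F$ has a complex place or $n$ is odd, and
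\item $[F_{\mathfrak p}(\mu_p):F_{\mathfrak p}]>n$ for every prime $\mathfrak p \mid p$ of $F$.
\end{itemize}
The second condition implies $p>n+1$. It holds for all $p>n+1$ that are unramified in $F$, and it passes to the layers of the cyclotomic $\Z_p$-extension. For $2 \le i \le n$, put
\[
A_i = K_{2i-2}(\cO_F)\otimes \Z_p, \qquad z_i = \zeta_F^*(1-i)/\Reg_i \in \Q^\times, \qquad z=\sum_{i=2}^n v(z_i).
\]
Here $\zeta_F^*$ denotes the leading coefficient, $\Reg_i$ is the Borel regulator (see \S\ref{subsec:volume}), and $v$ is the $p$-adic valuation.

Let $B$ be a central division algebra of degree $n$ over $F$ with the following invariants. At the real places, the invariant is $1/2$ if $n$ is even and $0$ if $n$ is odd. At the finite places, it is $1/n$ on a non-empty set $\Sigma$ of primes whose norms have order $[F(\mu_p):F]$ modulo $p$, and $0$ elsewhere. Such a $B$ exists, since $\Sigma$ can be given any cardinality. Fix a maximal order $\cO_B$. For a finite set $Q$ of primes, let $\Gamma_Q$ be the group of elements of $B$ of reduced norm $1$ that lie in $\cO_B$ locally outside $Q$. Let $Y$ be the symmetric space of $\SL_1(B\otimes\mathbb R)$. Then $M=\Gamma_\emptyset\backslash Y$ is a compact oriented orbifold of dimension
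\[
d=\sum_{i=2}^n (2i-1)d_i .
\]

Let $R=\Z/p^N$, and let $\cP$ be the set of primes $\q$ of $F$ with $\Nm\q\equiv 1 \pmod{p^N}$. For $\q \in \cP$, let $L_\q=\Hom(F_\q^\times,R)$. It has a basis $\ord_\q,\log_\q$, where $\ord_\q$ is the valuation and $\log_\q$ is any homomorphism that is surjective on units. To $\mu\in L_\q$ we attach a continuous Chern class
\[
\tau_i(\mu)\in H^{2i-1}(\SL_n(F_\q),R),
\]
which can be restricted to any $\Gamma_Q$. If $\q\notin Q$, the restriction comes from the finite group $\SL_n(\cO_F/\q)$. For finite $Q\subset \cP$ and $\lambda\in\prod_{\q\in Q}L_\q$, we construct a \emph{derivative}
\[
[M]_\lambda\in H_d(\Gamma_Q,R)
\]
of the fundamental class. A \emph{characteristic number of depth $t$} is an element
\[
\Big\langle \prod_{i=2}^n\prod_{k=1}^{d_i}\tau_i(\mu_{i,k}),\ [M]_\lambda\Big\rangle\in R,
\]
where $Q$ is arbitrary, $\lambda_\q\equiv\ord_\q \pmod{p^t}$ for all $\q\in Q$, and each $\mu_{i,k}$ lies in $L_\q$ for some $\q \in \cP$. Let $m_t$ be the least valuation of a characteristic number of depth $t$.

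\subsection{Main results}
\label{subsec:results}

Our main theorem gives the following description of the groups $A_i$.

\begin{thmA}
Suppose that $N>z$. Then, for every $t\ge 0$,
\[
m_t = z-\sum_{i=2}^n \len(p^tA_i).
\]
In particular, for $t \ge 1$, the group $\bigoplus_{i=2}^n A_i$ has exactly $m_t-m_{t-1}$ cyclic factors of order at least $p^t$.
\end{thmA}

If $F$ has a complex place, comparing $n$ with $n-1$ gives the isomorphism class of $A_n$. If $F$ is totally real, comparing $n$ with $n-2$ gives that of $A_{n-1}\oplus A_n$.

\begin{rem}
Structure theorems of this type go back to Kolyvagin \cite{Kol}, who used cyclotomic units and Gauss sums. Kurihara \cite{Kur} treated minus parts of CM fields using Stickelberger elements, and Sakamoto \cite{Sak} constructed a higher rank Euler system over totally real fields from their Iwasawa theory. B\"uy\"ukboduk's Kolyvagin systems \cite{Buy} assume the Rubin--Stark conjecture. We know of no earlier explicit system that determines these structures for a general number field.
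\end{rem}

Taking $t=0$ gives a divisibility in the direction of Lichtenbaum's conjecture \cite{Lic}, which under our hypotheses predicts that $\len(A_i)=v(z_i)$.

\begin{corB}
We have $\sum_{i=2}^n\len(A_i)\le\sum_{i=2}^n v(z_i)$. Equality holds if and only if some characteristic number is a unit, for one or every $N>z$.
\end{corB}

Equality is known for abelian $F$ \cite{HK03}; see \cite[\S4.1]{ElB} for a recent list of known cases of the equivariant conjecture.

Now let $X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $F(\mu_{p^\infty})$, let $\mathcal G=\Gal(F(\mu_{p^\infty})/F)$, and let $\omega$ be the Teichm\"uller character. Then $A_i\cong X(i-1)_{\mathcal G}$. For totally real $F$ we obtain a substitute for the formula that equates the even part of the class number with the index of the cyclotomic units.

\begin{corC}
Suppose that $F$ is totally real and $N>z$. Then
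\[
\sum_{i \text{ odd}} \len\big(X(i-1)_{\mathcal G}\big)=\sum_{i\text{ odd}}v(z_i)-m_0,
\]
where $3\le i\le n$. Greenberg's conjecture holds for the eigenspaces $X_{\omega^{1-i}}$ in this range if and only if the right side stays bounded along the cyclotomic $\Z_p$-extension of $F$.
\end{corC}

\begin{exmp}
Let $F=\Q$, $p\ge5$ and $n=p-2$. The eigenspaces in Corollary C include all the modules $X_\theta$ of \cite{WWE} of tame level $1$. By Theorem A, the $p$-rank of the class group of $\Q(\mu_p)$ is $m_1-m_0$.
\end{exmp}

\begin{rem}
We do not prove Greenberg's conjecture, so we do not remove the hypothesis of \cite{WWE}. Nor do we prove that $m_0=0$; Theorem A does not need this.
\end{rem}

\subsection{Derivatives of the fundamental class}
\label{subsec:intro-der}

For $\q\in\cP$, the modulus character of the Borel subgroup of $\SL_n(F_\q)$ is trivial in $R$. The flag variety therefore has an invariant $R$-valued measure. Integrating against it turns cohomology classes of the diagonal torus into extensions of the Steinberg representation by the trivial one. By duality for $\Gamma_Q$, a product of such extensions is a homology class. This is how we define $[M]_\lambda$.

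To describe its properties, put
\begin{align*}
H_i(Q)&=H^1(\cO_F[1/pQ],R(i)),\\
W_i(Q)&=\ker\Big(H^1(\cO_F[1/pQ],R(1-i))\to\bigoplus_{\mathfrak p\mid p}H^1(F_{\mathfrak p},R(1-i))\Big).
\end{align*}
Fix a primitive $p^N$-th root of unity in each $F_\q$. It identifies $H^1(F_\q,R(i))$ with $F_\q^\times\otimes R$, so that $\mu\in L_\q$ gives a functional $\mu^{(i)}$ on $H_i(Q)$. \'Etale Chern classes give a linear map $\tau_i:H_i(Q)^\vee\to H^{2i-1}(\Gamma_Q,R)$ that sends $\mu^{(i)}$ to $\tau_i(\mu)$. For $y=(y_2,\dots,y_n)$ with $y_i=(y_{i,k})_k\in(H_i(Q)^\vee)^{d_i}$, set
\[
\Phi_Q(\lambda;y)=\Big\langle\prod_{i,k}\tau_i(y_{i,k}),\ [M]_\lambda\Big\rangle .
\]
This is multilinear and alternating in each $y_i$. By construction it is given by a polynomial that is homogeneous of degree $n-1$ in each $\lambda_\q$. We may therefore evaluate it over $\Rb=W(\overline\F_p)/p^N$.

\begin{thmD}
The following hold, the first two as identities of polynomials.
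\begin{enumerate}[leftmargin=2em]
\item If $\q\notin Q$, then $\Phi_{Q\q}(\lambda,\ord_\q;y)=\Phi_Q(\lambda;y)$.
\item If some $y_{i,k}$ equals $\lambda_\q^{(i)}$ with $\q\in Q$, then $\Phi_Q(\lambda;y)=0$.
\item Let $\lambda\in\prod_{\q \in Q} (L_\q\otimes\Rb)$. Suppose that, for some $i$, there is $w\in W_i(Q)\otimes\Rb$ with $p^{N-1}w\ne0$ whose localization at each $\q\in Q$ is a multiple of $\lambda_\q$. Then $\Phi_Q(\lambda;y)=0$ for all $y$.
\end{enumerate}
\end{thmD}

In (3), local duality identifies $H^1(F_\q,R(1-i))$ with $L_\q$. For $n=2$, part (2) is the transverse condition of a Kolyvagin system \cite{MR04}, and its polarization, together with (1), is the finite-singular relation.

\begin{rem}
Extensions of Steinberg representations attached to homomorphisms of $F_\q^\times$ are used by Spie\ss\ \cite{Spi} and Gehrmann \cite{Geh} to define $\mathcal L$-invariants, and with torsion coefficients by Bergunde and Gehrmann \cite{BG}. Calegari and Venkatesh \cite{CV} related $K_2$ and $K_3$ to Eisenstein classes of arithmetic $3$-manifolds, and Venkatesh \cite{Ven} related derived Hecke operators on the trivial representation to $K$-theory. For imaginary quadratic fields, the index of a fundamental class in $K_3$ is computed from Lichtenbaum's formula in \cite{BdJ}. Huber and Kings \cite{HK11} proposed an integral study of Borel's argument. The analogue of our system for a torus is the regulator system of Mazur and Rubin \cite{MR11}.
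\end{rem}

\subsection{The determinant formula}
\label{subsec:intro-det}

If $Q$ is large enough, $H_i(Q)$ is free of rank $|Q|+d_i$. We can then form
\[
\Delta_{i,Q}(\lambda;y_i)=\det\big((\lambda_\q^{(i)})_{\q\in Q},\,y_{i,1},\dots,y_{i,d_i}\big).
\]
In \S\ref{subsec:det} we normalize these determinants compatibly and extend the definition to all $Q$. The resulting family is well defined up to one unit. It is a form of the Stark systems of \cite{MR16,San}. The following is our main theorem.

\begin{thmE}
For every $N \ge 1$, there is $c\in R$ such that
\[
\Phi_Q(\lambda;y)=c\prod_{i=2}^n\Delta_{i,Q}(\lambda;y_i)
\]
for all $Q$, $\lambda$ and $y$. If $N>z$, then $v(c)=z-\sum_i\len(A_i)$.
\end{thmE}

The first assertion is a rigidity statement, modeled on the theorem that Kolyvagin systems form a free module of rank one \cite{MR04,BSS}. That theorem does not apply here for $n>2$, because several weights occur at once and some may have rank zero. We use unique factorization in the polynomial ring of the $\lambda_\q$ instead.

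\subsection{Outline}

In \S\ref{sec:galois} we define the determinants and study their factors. In \S\ref{sec:chern} we construct the Chern classes. In \S\ref{sec:der} we construct the derivatives and prove Theorem D. In \S\ref{sec:det} we prove Theorem E. In \S\ref{sec:app} we deduce Theorem A and Corollaries B and C.

\subsection{Notation and conventions}

The letter $Q$ always denotes a finite subset of $\cP$, and $Q\q=Q\cup\{\q\}$. The index $i$ satisfies $2\le i\le n$. We write $V^\vee=\Hom_R(V,R)$, and $\len$ for length over $\Z_p$. The ring $R$ is self-injective, so functionals extend from submodules. We use the same letter for a functional and its restrictions. We put $\kappa=\overline\F_p$.

Our hypothesis implies that $\omega^j$ is non-trivial on the decomposition groups above $p$ for $1\le|j|\le n$. If $d_i=0$, then $F$ is totally real and $i$ is even, so $\omega^i$ is an even character and $\omega^{1-i}$ is an odd one.

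\section{Preliminaries on Galois cohomology}
\label{sec:galois}

In this section, we define the polynomials $\Delta_{i,Q}$ and determine how they change when a prime is added. We use Poitou--Tate duality and the Euler characteristic formula as in \cite[Ch.~VIII]{NSW}. We also use the isomorphisms
\begin{equation}
\label{eq:QL}
K_{2i-j}(\cO_F)\otimes\Z_p\cong H^j(\cO_F[1/p],\Z_p(i)) \qquad (j=1,2),
\end{equation}
which follow from the theorem of Voevodsky and Rost \cite[Thm.~VI.8.2]{Wei}. Since $i<p$, they are given up to a unit by the Chern classes of \cite{Sou}.

\subsection{Choosing primes}

\begin{lem}
\label{lem:cheb}
Consider only integers $j$ with $\omega^j\ne1$.
\begin{enumerate}[leftmargin=2em]
\item Given non-zero classes in $H^1(F,R(j))\otimes\Rb$ and $H^1(F,R(j'))\otimes\Rb$, there are infinitely many $\q\in\cP$ at which both are non-zero.
\item Let $J$ be a finite set for which the characters $\omega^j$, $j \in J$, are distinct. For $j\in J$, let $V_j'\subset V_j\subset H^1(F,R(j))[p]$ be finite subgroups with $\dim V_j/V_j'\le1$. Then there are infinitely many $\q\in\cP$ such that, for each $j$, the kernel of localization at $\q$ on $V_j$ is $V_j'$.
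\end{enumerate}
\end{lem}

\begin{proof}
Let $G'$ be the absolute Galois group of $F(\mu_{p^N})$. The abelian group $G_F/G'$ has an element that acts on $R(j)$ by a scalar not congruent to $1$ modulo $p$. Its cohomology with coefficients in $R(j)$ therefore vanishes, and $H^1(F,R(j))$ embeds in $\Hom_{G_F}(G',R(j))$. A class that is unramified at $\q\in\cP$ vanishes at $\q$ exactly when the corresponding homomorphism kills a Frobenius element. By Chebotarev's theorem, it is enough to find a suitable element of $G'$.

For (1), a group is not the union of two proper subgroups. For (2), consider the image of $G'$ in $\bigoplus_j\Hom(V_j,R(j)[p])$. It projects onto each summand. It is stable under $G_F$, which acts on the summands by distinct characters. So it is the whole sum.
\end{proof}

\subsection{Duality}

Under our identifications, the unramified classes in $H^1(F_\q,R(i))$ are the classes of units, and those in $H^1(F_\q,R(1-i))=L_\q$ are the multiples of $\ord_\q$. We write $w_\q\in L_\q$ for the localization of $w \in W_i(Q)$.

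\begin{prop}
\label{prop:PT}
\begin{enumerate}[leftmargin=2em]
\item The sequence $W_i(Q)\to\bigoplus_{\q\in Q}L_\q\to H_i(Q)^\vee$ is exact.
\item We have $W_i(\emptyset)\cong(A_i/p^N)^\vee$.
\item There is a set $Q_0$ with the following properties. For all $Q\supset Q_0$ and all $i$, the first map in $(1)$ is injective and $H_i(Q)$ is free of rank $|Q|+d_i$. Moreover, for $\q\notin Q$, the functional $\ord_\q^{(i)}$ gives an isomorphism $H_i(Q\q)/H_i(Q)\cong R$.
\item The functionals $\log_\q^{(i)}$ with $\q\notin Q$ span $H_i(Q)^\vee$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from the Poitou--Tate sequence. Let $Z(Q)$ be the kernel of the first map in (1). Since $H^0(F_{\mathfrak p},R(1-i))=0$ for $\mathfrak p\mid p$, duality also gives
\[
0\lra Z(Q)^\vee\lra H^2(\cO_F[1/pQ],R(i))\lra R^{|Q|}\lra0 .
\]
For $Q=\emptyset$, this and \eqref{eq:QL} give (2).

The group $Z(Q)$ consists of the classes in the finite group $W_i(\emptyset)$ that vanish at the primes of $Q$. By Lemma \ref{lem:cheb}, there is $Q_0$ such that it is zero for all $Q\supset Q_0$ and all $i$. Then $H^2$ is free of rank $|Q|$. As $H^0(F,\F_p(i))=0$, the complex $\RG(\cO_F[1/pQ],R(i))$ is represented by finite free modules in degrees $1$ and $2$, and its Euler characteristic is $-d_i$. Hence $H_i(Q)$ is free of the stated rank. The map $H_i(Q\q)/H_i(Q)\to R$ is injective, and so it is bijective by counting. This proves (3).

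Finally, Lemma \ref{lem:cheb} shows that no non-zero element of $H_i(Q)$ is killed by all the functionals in (4).
\end{proof}

We call $Q$ \emph{large} if it contains $Q_0$.

\subsection{Determinants}
\label{subsec:det}

Order $Q_0$, and fix a generator $\epsilon_{Q_0}$ of the module of top-degree alternating forms on $H_i(Q_0)^\vee$. For large $Q$, choose an order on $Q\smallsetminus Q_0$. By Proposition \ref{prop:PT}(3), there is a unique top-degree form $\epsilon_Q$ on $H_i(Q)^\vee$ such that $\epsilon_Q((\ord_\q^{(i)})_{\q\in Q\smallsetminus Q_0},-)$ is the pullback of $\epsilon_{Q_0}$, and it is a generator. Define
\[
\Delta_{i,Q}(\lambda;y_i)=\epsilon_Q\big((\lambda^{(i)}_\q)_{\q\in Q\smallsetminus Q_0},(\lambda^{(i)}_\q)_{\q\in Q_0},y_i\big).
\]
This does not depend on the order of $Q\smallsetminus Q_0$. It is linear in each $\lambda_\q$, and
\begin{equation}
\label{eq:Dcomp}
\Delta_{i,Q\q}(\lambda,\ord_\q;y_i)=\Delta_{i,Q}(\lambda;y_i).
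\end{equation}
We use \eqref{eq:Dcomp} to define $\Delta_{i,Q}$ when $Q$ is not large. This is legitimate because $H_i(Q)^\vee$ is always the quotient of $H_i(Q\q)^\vee$ by $\ord_\q^{(i)}$.

For large $Q$, let
\[
P_i(\lambda):R^{Q}\lra H_i(Q)^\vee
\]
be the map with columns $\lambda_\q^{(i)}$. The values of $\Delta_{i,Q}(\lambda;-)$ generate the ideal of maximal minors of $P_i(\lambda)$. We write $P_i(\ord)$ when $\lambda_\q=\ord_\q$ for all $\q$. By Proposition \ref{prop:PT}, its kernel is $W_i(\emptyset)$. Thus the diagonal entries $p^{a_k}$, $0 \le a_k \le N$, of the Smith form of $P_i(\ord)$ satisfy
\begin{equation}
\label{eq:smith}
\bigoplus_k\Z/p^{a_k}\simeq A_i/p^N .
\end{equation}

\subsection{Adding a prime}

Fix $i$ and a large $Q$. Let $\ell_1,\dots,\ell_m\in\bigoplus_{\q\in Q}L_\q$ be linearly independent modulo $p$, and let $P:R^m\to H_i(Q)^\vee$ be the map they define. For $\q'\notin Q$, write $H_i(Q\q')=H_i(Q)\oplus Rx'$ with $\ord_{\q'}^{(i)}(x')=1$. The map $R^{m+1}\to H_i(Q\q')^\vee$ defined by $\ell_1,\dots,\ell_m,\log_{\q'}$ has the form
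\begin{equation}
\label{eq:border}
P'=\begin{pmatrix}P&\varphi\\ \psi&*\end{pmatrix}.
\end{equation}
The border is controlled as follows.
\begin{itemize}[leftmargin=2em]
\item For $x\in H_i(Q)$, the value $\varphi(x)=\log_{\q'}^{(i)}(x)$ is a unit if and only if $p^{N-1}x$ is non-zero at $\q'$.
\item Let $\alpha\in R^m$ satisfy $\alpha\not\equiv0$ and $P\alpha\equiv0 \pmod p$. Then $p^{N-1}\sum\alpha_k\ell_k$ is the image of a non-zero class $w(\alpha)\in W_i(Q)[p]$. The value $\psi(\alpha)$ is a unit if and only if $w(\alpha)$ is non-zero at $\q'$.
\end{itemize}
For the last statement, the local pairings of $w(\alpha)$ with $x'$ sum to zero, which says that $w(\alpha)_{\q'}=-p^{N-1}\psi(\alpha)\ord_{\q'}$.

\begin{lem}
\label{lem:indep}
If $m\le|Q|+d_i$, there is $Q'\supset Q$ such that the $\ell_k$ and the $\log_{\q'}$, $\q'\in Q'\smallsetminus Q$, are linearly independent in $H_i(Q')^\vee/p$.
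\end{lem}

\begin{proof}
Suppose that $P$ is not injective modulo $p$. Then it is not surjective modulo $p$ either. Choose $\alpha \not\equiv 0$ in its kernel modulo $p$, and $x\not\equiv0$ that is killed modulo $p$ by its image. By Lemma \ref{lem:cheb}(1), there is $\q'$ for which $\psi(\alpha)$ and $\varphi(x)$ are units. Modulo $p$, we then have $\ker P'=\ker P\cap\ker\psi$, which is smaller than $\ker P$. Now repeat.
\end{proof}

Apply this with the $\ell_k$ equal to the $\ord_\q$, and use \eqref{eq:Dcomp}. After enlarging $Q_0$, we may and do assume that $\Delta_{i,Q}\not\equiv0\pmod p$ for all large $Q$ and all $i$.

\begin{lem}
\label{lem:drop}
Let $Q$ be large, and suppose that no $\lambda_\q$ is divisible by $p$. Let $p^{a_1},\dots,p^{a_s}$ be the diagonal entries of the Smith form of $P_i(\lambda)$, where $s=|Q|$ and $a_1\ge\dots\ge a_s$. If $a_1>0$, there are $\q' \notin Q$ and $y_i$ such that $\Delta_{i,Q\q'}(\lambda,\log_{\q'};y_i)$ is a unit times $p^{a_2+\dots+a_s}$.
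\end{lem}

\begin{proof}
Choose bases $(\alpha_k)$ of $R^Q$ and $(x_k)$ of $H_i(Q)$ with $P_i(\lambda)\alpha_k=p^{a_k}x_k^*$, where $(x_k^*)$ is the dual basis. In \eqref{eq:border}, put $\varphi_k=\varphi(x_k)$ and $\psi_k=\psi(\alpha_k)$. Let $a=\sum a_k$.

Suppose that $d_i>0$. Take $y_i=(x_1^*,x_{s+2}^*,\dots,x_{s+d_i}^*)$, extended by zero on $x'$. The determinant is a unit times $\psi_1\varphi_{s+1}p^{a-a_1}$. By Lemma \ref{lem:cheb}(1), we can make $\psi_1$ and $\varphi_{s+1}$ units.

Suppose that $d_i=0$. Modulo $p^a$, the determinant is a unit times $\sum_k\varphi_k\psi_kp^{a-a_k}$. Since $\omega^i\ne\omega^{1-i}$, Lemma \ref{lem:cheb}(2) lets us make $\varphi_1$ and $\psi_1$ units and $\varphi_2,\dots,\varphi_s$ divisible by $p$.
\end{proof}

\subsection{Common factors}

In this subsection we reduce modulo $p$ and extend scalars to $\kappa$. For large $Q$, let $\kappa[\lambda]$ be the polynomial ring in the $2|Q|$ coordinates of the $\lambda_\q$. We regard $\Delta_{i,Q}$ as a non-zero element of $\kappa[\lambda]\otimes\bigwedge^{d_i}H_i(Q)$, and we let $g_{i,Q}\in \kappa[\lambda]$ be the greatest common divisor of its coordinates. It is homogeneous of degree $0$ or $1$ in each $\lambda_\q$, and so it is squarefree. If $d_i=0$, then $g_{i,Q}=\Delta_{i,Q}$.

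\begin{prop}
\label{prop:sep}
Let $Q$ be large and $\q\in Q$. There is $Q'\supset Q$ such that
\begin{enumerate}[leftmargin=2em]
\item if $d_i>0$, then $g_{i,Q'}$ does not involve $\lambda_\q$, and
\item if $d_i=d_{j}=0$ and $i\ne j$, then $\Delta_{i,Q'}$ and $\Delta_{j,Q'}$ have no common factor that involves $\lambda_\q$.
\end{enumerate}
\end{prop}

\begin{proof}
Each condition persists when $Q'$ is enlarged. Indeed, under the specialization \eqref{eq:Dcomp}, a factor of degree $1$ in $\lambda_\q$ goes to a non-zero factor of degree $1$ in $\lambda_\q$. So we may treat one $i$, or one pair $i,j$, at a time. We write $\lambda=(\lambda_\q,\lambda')$.

(1) Apply Lemma \ref{lem:indep} to $\log_\q$ together with the valuations at all primes of $Q$. We obtain $Q'$ and $\lambda'$ such that $\ord_\q$, $\log_\q$ and the components of $\lambda'$ are linearly independent in $H_i(Q')^\vee\otimes \kappa$. Then $\Delta_{i,Q'}(\lambda_\q,\lambda';-)\ne0$ for every non-zero $\lambda_\q\in L_\q\otimes \kappa$. A factor of degree $1$ in $\lambda_\q$ would vanish at some such $\lambda_\q$.

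(2) Since $\Delta_{i,Q}$ is multilinear and non-zero, there is an $\F_p$-rational $\lambda'$ for which the linear form $\Delta_{i,Q}(-,\lambda')$ is non-zero. Let $\mu\ne0$ lie in its kernel. Then $P_i(\mu,\lambda')$ has corank one modulo $p$. The characters $\omega^i$, $\omega^{1-i}$ and $\omega^{1-j}$ are distinct. By Lemma \ref{lem:cheb}(2), we can therefore choose $\q'$ such that \eqref{eq:border} is invertible, as in Lemma \ref{lem:indep}, and such that all of $W_j(Q)[p]$ vanishes at $\q'$. Put $Q'=Q\q'$. The first property says that
\begin{equation}
\label{eq:nonzero}
\Delta_{i,Q'}(\mu,\lambda',\log_{\q'})\ne0 .
\end{equation}

Multiplication by $p^{N-1}$ identifies the kernel of $\bigoplus_{\mathfrak r\in Q}L_{\mathfrak r}/p\to H_j(Q)^\vee/p$ with $W_j(Q)[p]$. By the second property, this kernel also maps to zero in $H_j(Q')^\vee/p$. So $\Delta_{j,Q'}$ vanishes wherever $\Delta_{j,Q}$ does, and it is divisible by the squarefree polynomial $\Delta_{j,Q}$.

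Suppose that $f$ is an irreducible common factor of $\Delta_{i,Q'}$ and $\Delta_{j,Q'}$ that involves $\lambda_\q$. Comparing degrees in $\lambda_\q$ shows that $f$ divides $\Delta_{j,Q}$, so $f$ does not involve $\lambda_{\q'}$. By \eqref{eq:Dcomp}, it divides $\Delta_{i,Q}$, with a quotient that is independent of $\lambda_\q$ and non-zero at $\lambda'$. Hence $f(\mu,\lambda')=0$, contradicting \eqref{eq:nonzero}.
\end{proof}

\section{Chern classes}
\label{sec:chern}

In this section, we define the classes $\tau_i$ and compute their local versions on the diagonal torus.

\subsection{Global classes}

Let $C$ be a complex of $R$-modules. Since $R$ is self-injective, a functional $y:H^b(C)\to R$ is induced by a unique morphism $C\to R[-b]$ in the derived category. If a group $H$ acts trivially on $C$, we obtain a map
\[
y_*:H^m(H,C)\lra H^{m-b}(H,R).
\]
It is linear in $y$, and natural in $H$ and $C$.

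The group $\Gamma_Q$ acts by left multiplication on the vector bundle $\cE=\cO_B[1/pQ]$ over $\Spec\cO_F[1/pQ]$. Grothendieck's equivariant Chern classes \cite{Gro} give Newton classes
\[
s_j(\cE)\in H^{2j}\big(\Gamma_Q,\RG(\cO_F[1/pQ],R(j))\big),
\]
the power sums of the Chern roots. For $y\in H_i(Q)^\vee$, define
\[
\tau_i(y)=n^{-1}y_*s_i(\cE)\in H^{2i-1}(\Gamma_Q,R).
\]
These classes are compatible with restriction from $\Gamma_{Q\q}$ to $\Gamma_Q$.

\subsection{Local classes}

We need to know that the local Chern classes are continuous.

\begin{lem}
\label{lem:cts}
Let $E=F_\q$, let $\mathbf H$ be a linear algebraic group over $E$, and let $H=\mathbf H(E)$. An algebraic representation of $\mathbf H$ has Chern classes in the continuous cohomology groups $H^{2j}(H\times G_E,R(j))$. They are natural in $\mathbf H$, satisfy the Whitney formula, and restrict to the equivariant Chern classes of the abstract group $H$.
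\end{lem}

\begin{proof}
For an affine $E$-scheme $Z$ of finite type, let $\mathcal S(Z)$ be the topos of sheaves on the topological space $Z(E)$ with an action of $G_E$, such that each section is locally fixed by an open subgroup. To an \'etale map $U\to Z$, attach the sheaf of lifts to $U(\overline E)$ that are locally continuous maps to $U(E')$ for some finite $E'/E$. By the implicit function theorem, its stalk at a point of $Z(E)$ is the geometric fiber of $U$ there. This functor therefore preserves finite limits and coverings. It defines a morphism $\mathcal S(Z)\to Z_{\text{\'et}}$, natural in $Z$, which restricts at each point to the usual morphism from $(\Spec E)_{\text{\'et}}$.

The space $Z(E)$ is a disjoint union of profinite sets. So the cohomology of $\mathcal S(Z)$ with coefficients in $R(j)$ is computed by the locally constant functions on $Z(E)\times G_E^\bullet$. Apply this to the terms $\mathbf H^m$ of the simplicial classifying scheme of $\mathbf H$. We obtain a multiplicative map from its \'etale cohomology to the continuous cohomology of $H\times G_E$. The images of the \'etale Chern classes have the stated properties.
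\end{proof}

For $\q\in\cP$, fix an isomorphism $\cO_B\otimes_{\cO_F}\cO_\q\simeq M_n(\cO_\q)$; note that $\q\notin\Sigma$. Let $G=\SL_n(F_\q)$, and let $s_j$ be the continuous Newton class of its standard representation. An element $\mu\in L_\q$ is a functional on $H^1(F_\q,R(i))$, and we put
\[
\tau_i(\mu)=\mu_*s_i\in H^{2i-1}(G,R).
\]
In the same way, the identification $H^0(F_\q,R(j))=R$ turns $s_j$ into a class $\gamma_j\in H^{2j}(G,R)$.

Let $T\subset G$ be the diagonal torus. For a cohomology class $x$ of $F_\q^\times$, write $x_1,\dots,x_n$ for its pullbacks to $T$ by the diagonal entries. If $\mu\in L_\q=H^1(F_\q^\times,R)$, then $\sum_k\mu_k=0$.

\begin{lem}
\label{lem:chern}
\begin{enumerate}[leftmargin=2em]
\item For every $Q$, the restriction of $\tau_i(\mu)$ to $\Gamma_Q$ is $\tau_i(\mu^{(i)})$, and the restriction of $\gamma_j$ is zero for $1\le j\le n$.
\item There is $u\in H^2(F_\q^\times,R)$ such that
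\[
\tau_i(\mu)|_T=\pm i\sum_{k=1}^n u_k^{i-1}\mu_k,\qquad \gamma_j|_T=\sum_{k=1}^n u_k^j .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Over $F_\q$, the bundle $\cE$ is the sum of $n$ copies of the standard representation. So (1) follows from the naturality of $y_*$ and the vanishing of $H^0(F,R(j))$.

For (2), the groups $H^b(F_\q,R(j))$ are free, so the K\"unneth formula applies. The first Chern class of the identity character of $\mathbb G_m$ has the form $u\otimes1+e$. Here $e\in H^1(F_\q^\times,R)\otimes H^1(F_\q,R(1))$ is the Kummer map, up to sign. There is no component of bidegree $(0,2)$, as one sees by restricting to the trivial group. The components of $(u+e)^j$ of bidegrees $(2j,0)$ and $(2j-1,1)$ are $u^j$ and $ju^{j-1}e$. Now sum over the diagonal characters of $T$.
\end{proof}

\section{Derivatives of the fundamental class}
\label{sec:der}

In this section, we construct the classes $[M]_\lambda$ and prove Theorem D.

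\subsection{The local construction}

Fix $\q\in\cP$ and keep the notation $G$ and $T$. Let $U$ be the upper triangular unipotent subgroup. Write $D(G)$ for the derived category of smooth $R[G]$-modules, so that $\Hom_{D(G)}(R,R[m])$ is the continuous cohomology group $H^m(G,R)$.

Let $C_\q$ be the complex of finitely supported simplicial cochains on the Bruhat--Tits building of $G$, with coefficients in $R$. We orient simplices by the types of their vertices, and give type $0$ to the vertex fixed by $\SL_n(\cO_\q)$. The complex lies in degrees $0,\dots,n-1$. Its cohomology is the Steinberg representation, although we do not use this. Let
\[
\varepsilon_\q:C_\q\lra R
\]
be the chain map that sums a $0$-cochain over the vertices of type $0$. Write $o=\ord_\q$.

\begin{prop}
\label{prop:theta}
There are $R$-linear maps
\[
\Theta:H^{n-1+m}(T,R)\lra\Hom_{D(G)}(C_\q,R[m])
\]
such that $\Theta(a|_T\cdot\beta)=a\circ\Theta(\beta)$ for $a\in H^*(G,R)$, and $\Theta(o_1\cdots o_{n-1})=\varepsilon_\q$.
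\end{prop}

\begin{proof}
Let $\cA$ be the apartment of $T$. Every $U$-orbit of simplices contains exactly one simplex of $\cA$. If $\sigma\subset\sigma'$ lie in $\cA$, the number of $U$-translates of $\sigma'$ that contain $\sigma$ is the index $[U_\sigma:U_{\sigma'}]$ of the stabilizers. This is a power of $\Nm\q$, so it equals $1$ in $R$. Hence the complex of coinvariants $(C_\q)_U$ is the complex $C_c^*(\cA,R)$ of finitely supported cochains on $\cA$. An orientation of $\cA$ identifies it with $R[1-n]$ in $D(T)$.

Let $I=C^\infty(TU\backslash G,R)$. The functor of $U$-coinvariants is exact, because $\q\nmid p$. Its right adjoint, unnormalized parabolic induction, is also exact. Therefore
\[
H^{n-1+m}(T,R)=\Hom_{D(T)}((C_\q)_U,R[m])=\Hom_{D(G)}(C_\q,I[m]).
\]
Since $H^*(TU,R)=H^*(T,R)$, multiplication by $a|_T$ on the left corresponds to composition with $a\otimes\mathrm{id}_I$ on the right.

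Consider the $\SL_n(\cO_\q)$-invariant measure on $TU\backslash G$ that gives mass $1$ to each residue class of flags. It takes values in $\Z[1/\Nm\q]$. Its translates under $G$ differ from it by locally constant functions whose values are powers of $\Nm\q$. So its reduction modulo $p^N$ is $G$-invariant. Its total mass is the number of flags over $\cO_F/\q$, which is congruent to the unit $n!$. We obtain a $G$-map $\rho:I\to R$ with $\rho(1)=1$. Define $\Theta$ by composing with $\rho$. The first property follows.

The vertices of type $0$ in $\cA$ form one free orbit of the lattice $T/T(\cO_\q)$, and $o_1,\dots,o_{n-1}$ come from a basis of its dual. For a suitable orientation, $o_1\cdots o_{n-1}$ is thus Poincar\'e dual to a point of the torus $\cA/T$. It is represented by the chain map $C_c^*(\cA,R)\to R$ that sums over the vertices of type $0$. The adjoint map $C_\q\to I$ is $\varepsilon_\q$ followed by the inclusion of the constants. Since $\rho(1)=1$, the second property follows.
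\end{proof}

For $\lambda\in L_\q$, define
\[
\xi_\q(\lambda)=\Theta(\lambda_1\cdots\lambda_{n-1})\in\Hom_{D(G)}(C_\q,R).
\]
This is a homogeneous polynomial of degree $n-1$ in $\lambda$, and $\xi_\q(\ord_\q)=\varepsilon_\q$.

\begin{prop}
\label{prop:local}
\begin{enumerate}[leftmargin=2em]
\item We have $\tau_i(\lambda)\circ\xi_\q(\lambda)=0$ as a polynomial in $\lambda$.
\item For each $i$ and each $\mu\in L_\q$, there are $\eta,\eta'\in\Hom_{D(G)}(C_\q,R[*])$ with
\[
\tau_n(\mu)\circ\varepsilon_\q=\tau_i(\ord_\q)\circ\eta+\gamma_{i-1}\circ\eta' .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:theta} and Lemma \ref{lem:chern}(2), both parts reduce to identities in $H^*(T,R)$. Classes of degree one have square zero, and $\lambda_n=-\lambda_1-\dots-\lambda_{n-1}$. So every $\lambda_k$ kills $\lambda_1\cdots\lambda_{n-1}$, which gives (1).

For (2), put $\Omega=o_1\cdots o_{n-1}$ and
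\[
\bar\nu=\frac1n\sum_{k=1}^n u_k^{n-i}\mu_k,\qquad \nu^{[k]}=u_k^{n-i}\mu_k-\bar\nu,\qquad
\beta=\sum_{k=1}^{n-1}(-1)^k\nu^{[k]}\,o_1\cdots\widehat{o_k}\cdots o_{n-1}.
\]
Then $o_k\beta=\nu^{[k]}\Omega$ for $k<n$. The same holds for $k=n$, since $\sum_k o_k=0$ and $\sum_k\nu^{[k]}=0$. Therefore
\[
\Big(\sum_k u_k^{i-1}o_k\Big)\beta=\Big(\sum_k u_k^{n-1}\mu_k\Big)\Omega-\Big(\sum_k u_k^{i-1}\Big)\bar\nu\,\Omega .
\]
Apply $\Theta$, and recall that $i$ and $n$ are units.
\end{proof}

\subsection{The global construction}

The group $B^\times$ has no element of order $p$, because $[F(\mu_p):F]>n$. Let $\Gamma \subset \SL_1(B)$ be commensurable with $\Gamma_\emptyset$. It acts properly and cocompactly on $Y$, preserving the orientation, with stabilizers of order prime to $p$. Hence $H^m(\Gamma,R)=0$ for $m>d$, and integration over the orbifold $\Gamma\backslash Y$ gives an isomorphism $H^d(\Gamma,R)\cong R$. These isomorphisms commute with corestriction.

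Let $C_Q=\bigotimes_{\q\in Q}C_\q$, regarded as an object of the derived category $D(\Gamma_Q)$ of $R[\Gamma_Q]$-modules. Since $d>0$, strong approximation shows that $\Gamma_Q$ is dense in $\prod_{\q\in Q}\SL_n(F_\q)$. So the term of degree $a$ of $C_Q$ is $\bigoplus_\sigma R[\Gamma_Q/\Gamma_\sigma]$, where $\sigma$ runs over the $a$-dimensional faces of a fixed product of chambers. The stabilizers $\Gamma_\sigma$ are commensurable with $\Gamma_\emptyset$, which is the stabilizer of the base vertex. The projection $C_Q\to R[\Gamma_Q/\Gamma_\emptyset]$ is a chain map. By Shapiro's lemma, it induces
\[
\iota_Q:H^d(\Gamma_\emptyset,R)\lra\Hom_{D(\Gamma_Q)}(C_Q,R[d]).
\]

\begin{lem}
The map $\iota_Q$ is an isomorphism.
\end{lem}

\begin{proof}
Filter $C_Q$ by degree. A face $\sigma$ of dimension $a$ contributes $H^{m+a}(\Gamma_\sigma,R)$ to $\Hom(C_Q,R[m])$, and the first differential is an alternating sum of corestrictions. By the vanishing above degree $d$, the group $\Hom(C_Q,R[d])$ is the cokernel of
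\[
\bigoplus_{\dim\sigma=1}H^d(\Gamma_\sigma,R)\lra\bigoplus_{\dim\sigma=0}H^d(\Gamma_\sigma,R).
\]
Integration identifies this with the boundary map of the $1$-skeleton of the product of chambers, which is connected.
\end{proof}

Let $\int_Q:\Hom_{D(\Gamma_Q)}(C_Q,R[d])\to R$ be $\iota_Q^{-1}$ followed by integration over $M$. For $\q\notin Q$, the map $\iota_{Q\q}$ is $\iota_Q$ followed by the map induced by the projection $C_{Q\q}\to C_Q\otimes R[\Gamma_{Q\q}/\Gamma_Q]$. The latter map sends the restriction of $f\in\Hom_{D(\Gamma_{Q\q})}(C_Q,R[d])$ to $f\otimes\varepsilon_\q$. Thus
\begin{equation}
\label{eq:trace}
\int_{Q\q}f\otimes\varepsilon_\q=\int_Q f|_{\Gamma_Q}.
\end{equation}

\begin{defn}
For $\lambda\in\prod_{\q\in Q}L_\q$, let $\xi_Q(\lambda)=\bigotimes_\q\xi_\q(\lambda_\q)\in\Hom_{D(\Gamma_Q)}(C_Q,R)$. The \emph{derivative} $[M]_\lambda$ is the element of $H_d(\Gamma_Q,R)=H^d(\Gamma_Q,R)^\vee$ given by
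\[
\langle x,[M]_\lambda\rangle=\int_Q x\circ\xi_Q(\lambda).
\]
\end{defn}

Here we use that the homology groups of $\Gamma_Q$ with coefficients in $R$ are finite. The tensor products are derived ones, since the $C_\q$ are bounded complexes of free $R$-modules. In particular, composing a cohomology class with a tensor product of morphisms is the same, up to sign, as composing it with any one factor. For $Q=\emptyset$ we recover $[M]$.

\subsection{The relations}

\begin{proof}[Proof of Theorem D]
Part (1) follows from \eqref{eq:trace} and $\xi_\q(\ord_\q)=\varepsilon_\q$. Part (2) follows from Lemma \ref{lem:chern}(1) and Proposition \ref{prop:local}(1).

For (3), tensor all groups with $\Rb$, and write $w_\q=b_\q\lambda_\q$ for $\q\in Q$. Let $\q'\in\cP\smallsetminus Q$ be a prime at which $p^{N-1}w$ is non-zero. Then $w_{\q'}=b\cdot\ord_{\q'}$ with $b$ a unit. By Proposition \ref{prop:PT}(1) and Lemma \ref{lem:chern}(1), we have
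\[
b\,\tau_i(\ord_{\q'})=-\sum_{\q\in Q}b_\q\,\tau_i(\lambda_\q)
\]
in the cohomology of $\Gamma_{Q\q'}$. By Proposition \ref{prop:local}(1), the right side kills $\xi_Q(\lambda)\otimes\eta$ for every morphism $\eta:C_{\q'}\to R[*]$. Hence so does $\tau_i(\ord_{\q'})$. The class $\gamma_{i-1}$ at $\q'$ vanishes on $\Gamma_{Q\q'}$. Proposition \ref{prop:local}(2) now gives
\[
\tau_n(\log_{\q'})\circ(\xi_Q(\lambda)\otimes\varepsilon_{\q'})=0 .
\]
Recall that $d_n>0$. Extend the other functionals in $y$ to level $Q\q'$ and use \eqref{eq:trace}. We find that $\Phi_Q(\lambda;y)=0$ whenever $y_{n,1}=\log_{\q'}^{(n)}$.

These functionals span $H_n(Q)^\vee$ as $\q'$ varies. Indeed, for any non-zero $x\in H_n(Q)$, Lemma \ref{lem:cheb}(1) gives a prime $\q'$ at which both $x$ and $p^{N-1}w$ are non-zero. This proves (3).
\end{proof}

\section{The determinant formula}
\label{sec:det}

In this section, we prove Theorem E. We write $\Delta_Q=\prod_i\Delta_{i,Q}$.

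\subsection{Rigidity}

\begin{prop}
\label{prop:rigid}
There is $c\in R$ such that $\Phi_Q=c\Delta_Q$ for all $Q$.
\end{prop}

\begin{proof}
By Theorem D(1) and \eqref{eq:Dcomp}, it is enough to consider large $Q$. Then $\Phi_Q$ and $\Delta_Q$ are polynomials in $\lambda$ with coefficients in the free module $\bigotimes_i\bigwedge^{d_i}H_i(Q)$. Both are homogeneous of degree $n-1$ in each $\lambda_\q$.

Suppose that $0\le a<N$ and that we have found $c$ with $\Phi_Q\equiv c\Delta_Q\pmod{p^a}$ for all large $Q$. Let $\Psi_Q$ be the reduction of $(\Phi_Q-c\Delta_Q)/p^a$ modulo $p$. It satisfies the identities (1) and (2) of Theorem D. We show that $\Psi_Q=h\Delta_Q$ over $\kappa$ for a constant $h$. This constant lies in $\F_p$, and it is independent of $Q$ because $\Delta_{Q_0}\not\equiv0 \pmod p$. The proposition then follows by induction on $a$.

\emph{Step 1: the ratio is a rational function.} Over the field $\kappa(\lambda)$, the functionals $\lambda_\q^{(i)}$ are linearly independent, since $\Delta_{i,Q}\not\equiv0 \pmod p$. The quotient of $H_i(Q)^\vee\otimes \kappa(\lambda)$ by their span has dimension $d_i$. By (2), $\Psi_Q$ is an alternating form of top degree on this quotient in the variable $y_i$, for each $i$. So is $\Delta_Q$. Hence
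\[
\Psi_Q=h_Q\Delta_Q,\qquad h_Q\in \kappa(\lambda),
\]
and $h_Q$ is homogeneous of degree $0$ in each $\lambda_\q$. The greatest common divisor of the coordinates of $\Delta_Q$ is $\prod_ig_{i,Q}$. So $g_Q=h_Q\prod_ig_{i,Q}$ is a polynomial, and it is a greatest common divisor of the coordinates of $\Psi_Q$.

\emph{Step 2: if $d_i=0$, then $\Delta_{i,Q}$ divides $g_Q$.} Since $\Delta_{i,Q}$ is squarefree, it suffices to show that $\Psi_Q$ vanishes on a dense subset of the hypersurface $\Delta_{i,Q}=0$. Take a smooth $\kappa$-point of the hypersurface at which every $\lambda_\q$ is non-zero. Such points are dense, because each condition $\lambda_\q=0$ has codimension two. By smoothness, the point lifts to a point $\lambda$ over $\Rb$ with $\Delta_{i,Q}(\lambda)=0$.

Some partial derivative of $\det P_i$ is a unit at $\lambda$, so some minor of $P_i(\lambda)$ of size $|Q|-1$ is a unit. A column of the adjugate matrix then gives $(b_\q)\not\equiv0\pmod p$ with $\sum b_\q\lambda_\q^{(i)}=0$. By Proposition \ref{prop:PT}(1), there is $w\in W_i(Q)\otimes\Rb$ with $w_\q=b_\q\lambda_\q$ for all $\q \in Q$. Some $w_\q$ is non-zero modulo $p$, so $p^{N-1}w\ne0$. Theorem D(3) gives $\Phi_Q(\lambda;-)=0$. Since also $\Delta_Q(\lambda;-)=0$, and $a<N$, we conclude that $\Psi_Q$ vanishes at the given point.

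\emph{Step 3: the ratio is constant.} Let $\q\in Q$, and choose $Q'$ as in Proposition \ref{prop:sep}. The irreducible factors of $\prod_ig_{i,Q'}$ that involve $\lambda_\q$ occur with multiplicity one, and each divides some $\Delta_{i,Q'}$ with $d_i=0$. By Step 2, they all divide $g_{Q'}$. So the denominator of $h_{Q'}$ does not involve $\lambda_\q$. As $h_{Q'}$ has degree $0$ in $\lambda_\q$, it is independent of $\lambda_\q$. Equivalently,
\[
\Psi_{Q'}(\lambda)\otimes\Delta_{Q'}(\tilde\lambda)=\Delta_{Q'}(\lambda)\otimes\Psi_{Q'}(\tilde\lambda)
\]
whenever $\lambda$ and $\tilde\lambda$ differ only at $\q$. Specializing to the valuations at the primes of $Q'\smallsetminus Q$ gives the same identity for $Q$. Hence $h_Q$ is independent of $\lambda_\q$. This holds for every $\q \in Q$, so $h_Q$ is constant.
\end{proof}

\subsection{The volume}
\label{subsec:volume}

To find $v(c)$, we follow Borel's computation \cite{Bo77}, keeping track of the powers of $p$.

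The compact dual of the symmetric space of $\SL_m(F\otimes\mathbb R)$ is
\[
Y_m^c=(\SU(m)/\mathrm{SO}(m))^{r_1}\times\SU(m)^{r_2}.
\]
For $m$ large, invariant differential forms identify the real cohomology of $Y_m^c$ with that of $\SL_m(\cO_F)$ in any given range of degrees \cite{Bo74}. This gives an isomorphism
\[
K_{2i-1}(\cO_F)\otimes\mathbb R\cong\pi_{2i-1}(Y_m^c)\otimes\mathbb R .
\]
We define $\Reg_i$ to be $\pi^{d_i}$ times the covolume of $K_{2i-1}(\cO_F)$ relative to the lattice given by $\pi_{2i-1}(Y_m^c)$. Up to a power of $2$, this is the usual normalization. Borel proved that $z_i\in\Q^\times$.

The module $H^1(\cO_F[1/p],\Z_p(i))$ is free of rank $d_i$. Choose a basis of its dual, and lift it to morphisms $\RG(\cO_F[1/p],\Z_p(i))\to\Z_p[-1]$. Reduction modulo $p^N$ gives functionals $y^\circ_{i,k}\in H_i(\emptyset)^\vee$.

\begin{prop}
\label{prop:vol}
We have $z\ge0$, and $\Phi_\emptyset(y^\circ)$ is a unit times $p^z$.
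\end{prop}

\begin{proof}
Add to $\cO_B$ a projective $\cO_F$-module with trivial action so as to make it free. This gives a map $\Gamma_\emptyset\to\SL_m(\cO_F)$, with $m$ as large as we wish. Let $e_{i,k}\in H^{2i-1}(\SL(\cO_F),\Q)$ be the primitive classes dual to a basis of $K_{2i-1}(\cO_F)$ modulo torsion, and put
\[
\mathfrak n=\int_M\prod_{i,k}e_{i,k}\in\Q .
\]
As $N$ varies, the $\tau_i(y^\circ_{i,k})$ are the restrictions of classes in $H^{2i-1}(\SL(\cO_F),\Z_p)$. These classes are primitive, because $s_i$ is additive. On $K_{2i-1}(\cO_F)$, the class $s_i$ agrees with $\pm i$ times the $i$-th Chern class. By \eqref{eq:QL}, our classes therefore give a basis of $\Hom(K_{2i-1}(\cO_F),\Z_p)$. Hence $\mathfrak n\in\Z_p$, and $\Phi_\emptyset(y^\circ)$ is a unit times $\mathfrak n$. It remains to show that $v(\mathfrak n)=z$. We write $\sim$ for equality up to $\Z_{(p)}^\times$.

Let $\beta_{i,k}$ be the primitive classes of $Y_m^c$ dual to a basis of $\pi_{2i-1}(Y_m^c)$ modulo torsion, each supported on one factor. The Hurewicz map of $\SU(m)$ in degree $2i-1$ has index $(i-1)!$ in the primitive homology, and this is prime to $p$. So, up to $\sim$, the $\beta_{i,k}$ are the standard generators of $H^*(\SU(m),\Z)$ or their pullbacks by the Cartan embedding.

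The compact dual $Y^c$ of $Y$ has a factor $\SU(n)$ for each complex place. For each real place, it has a factor $\SU(n)/\mathrm{SO}(n)$ if $n$ is odd and $\SU(n)/\mathrm{Sp}(n/2)$ if $n$ is even. Over $\Z[1/2]$, the cohomology of each factor is the exterior algebra on the corresponding standard classes of degree $2i-1$, with $i$ odd at the real places \cite{MT}. On each factor, the map $Y^c\to Y_m^c$ comes from $n$ copies of the standard representation. It follows that $\int_{Y^c}\prod\beta_{i,k}\sim1$. Proportionality of invariant forms now gives
\[
\mathfrak n\prod_i\pi^{-d_i}\Reg_i\sim\int_M\prod_{i,k}\beta_{i,k}\sim V,
\]
where $V$ is the covolume of $\Gamma_\emptyset$ for the Haar measure that gives the compact real form volume $1$.

Prasad's formula \cite[Thm.~3.7]{Pra}, applied to $\SL_1(B)$, reads
\[
V=|D_F|^{(n^2-1)/2}\prod_{i=2}^n\bigg(\Big(\frac{(i-1)!}{(2\pi)^i}\Big)^{[F:\Q]}\zeta_F(i)\bigg)\cdot\prod_{\mathfrak l\in\Sigma}\prod_{j=1}^{n-1}(\Nm\mathfrak l^{\,j}-1),
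\]
where $D_F$ is the discriminant. The last product is prime to $p$ by the choice of $\Sigma$. The functional equation gives
\[
|D_F|^{i-1/2}\Big(\frac{(i-1)!}{(2\pi)^i}\Big)^{[F:\Q]}\zeta_F(i)\sim\pi^{-d_i}\zeta_F^*(1-i).
\]
Since $\sum_{i=2}^n(i-1/2)=(n^2-1)/2$, we obtain $\mathfrak n\sim\prod_iz_i$.
\end{proof}

\begin{proof}[Proof of Theorem E]
The first assertion is Proposition \ref{prop:rigid}. Suppose that $N>z$. Then $c\Delta_\emptyset(y^\circ)\ne0$ by Proposition \ref{prop:vol}.

Fix $i$ and a large $Q$ of cardinality $s$. Choose a basis $(x_k)$ of $H_i(Q)$ that puts $P_i(\ord)$ in Smith form, with entries $p^{a_k}$. Then $\Delta_{i,\emptyset}(y_i^\circ)$ is a unit times
\[
p^{\sum a_k}\det\big(y^\circ_{i,k}(x_{s+l})\big)_{1\le k,l\le d_i}.
\]
As this is non-zero, every $a_k$ is less than $N$. So $\sum a_k=\len(A_i)$ by \eqref{eq:smith}. Moreover, the elements $p^{N-1}x_{s+l}$ form a basis of $p^{N-1}H_i(\emptyset)$. This space contains $p^{N-1}(H^1(\cO_F[1/p],\Z_p(i))/p^N)$, and equals it by dimension. So the last determinant is a unit, by the choice of $y^\circ$. Comparing valuations in $\Phi_\emptyset(y^\circ)=c\Delta_\emptyset(y^\circ)$ gives $z=v(c)+\sum_i\len(A_i)$.
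\end{proof}

\section{The structure of $K$-groups and other applications}
\label{sec:app}

In this section, we deduce the results of \S\ref{subsec:results}. We assume that $N>z$. By Theorem E, we then have $\sum_i\len(A_i)<N$.

\subsection{Elementary divisors}

Fix $t \ge 0$, and put $l_i=\len(A_i/p^t)$.

\begin{lem}
\label{lem:depth}
\begin{enumerate}[leftmargin=2em]
\item After the substitution $\lambda_\q=\ord_\q+p^t\mu_\q$, the polynomial $\Delta_{i,Q}$ in the $\mu_\q$ is divisible by $p^{l_i}$.
\item There are $Q$, $y_i$ and $b_\q\in R$ such that $\Delta_{i,Q}(\lambda;y_i)$ has valuation $l_i$ at the point $\lambda_\q=\ord_\q+p^tb_\q\log_\q$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $Q$ large. We have $P_i(\lambda)\equiv P_i(\ord)\pmod{p^t}$. In bases that put $P_i(\ord)$ in Smith form, the $k$-th column of $P_i(\lambda)$ is therefore divisible by $p^{\min(a_k,t)}$. With \eqref{eq:smith}, this gives (1).

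For (2), choose $Q$, $y_i$ and the $b_\q$ so that the valuation $\nu$ of $\Delta_{i,Q}(\lambda;y_i)$ is least. Then $\nu\le\len(A_i)<N$. Let $a_1'\ge a_2'\ge\cdots$ be the exponents in the Smith form of $P_i(\lambda)$, so that $\nu=\sum a_k'$. Suppose that $a_1'>t$, and take $\q'$ and $y_i'$ from Lemma \ref{lem:drop}. Then
\[
\Delta_{i,Q\q'}(\lambda,\ord_{\q'}+p^t\log_{\q'};y_i')=\Delta_{i,Q}(\lambda;y_i')+p^t\Delta_{i,Q\q'}(\lambda,\log_{\q'};y_i')
\]
has valuation $\nu-a_1'+t<\nu$, a contradiction. So $\nu=\sum\min(a_k',t)$. This sum depends only on $P_i(\lambda)$ modulo $p^t$, and hence it equals $l_i$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{lem:chern}(1) and Proposition \ref{prop:PT}(4), the number $m_t$ is the least valuation of $\Phi_Q(\lambda;y)$ over all $Q$, all $y$, and all $\lambda$ with $\lambda_\q\equiv\ord_\q\pmod{p^t}$. Theorem E and Lemma \ref{lem:depth}(1) give $m_t\ge v(c)+\sum_il_i$.

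For the reverse inequality, use \eqref{eq:Dcomp} to choose the same $Q$ for all $i$ in Lemma \ref{lem:depth}(2). As a polynomial in the $b_\q$, each $\Delta_{i,Q}(\lambda;y_i)$ is $p^{l_i}f_i$, where $f_i$ is non-zero modulo $p$ and has degree at most $1$ in each variable. The product of the $f_i$ has degree at most $n-1<p$ in each variable, so it is non-zero at some point of $\F_p^{Q}$. Therefore
\[
m_t=v(c)+\sum_il_i=z-\sum_i\len(p^tA_i).
\]
Finally, $\len(p^{t-1}A_i)-\len(p^tA_i)$ is the number of cyclic factors of $A_i$ of order at least $p^t$.
\end{proof}

Corollary B is the case $t=0$.

\subsection{Iwasawa modules}

\begin{proof}[Proof of Corollary C]
Let $\mathbf H^2=\varprojlim_m H^2(\cO_{F(\mu_{p^m})}[1/p],\Z_p(1))$. Kummer theory gives a map $X\to\mathbf H^2$ whose kernel and cokernel are subquotients of the permutation module on the primes above $p$; compare \cite[\S6.1]{WWE}. Their $\omega^{1-i}$-eigenspaces vanish, since $\omega^{1-i}$ is non-trivial on the decomposition groups above $p$. Cohomology in the top degree commutes with coinvariants. So \eqref{eq:QL} gives $A_i\cong X(i-1)_{\mathcal G}$, for any $F$ satisfying our hypotheses.

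If $F$ is totally real and $i$ is even, then $z_i=\zeta_F(1-i)$ and $H^1(\cO_F[1/p],\Z_p(i))=0$. In this case $\len(A_i)=v(z_i)$ by Wiles \cite[Thm.~1.6]{Wil}. Subtracting these equalities from the case $t=0$ of Theorem A gives the formula.

Apply the formula to each layer $F_m$ of the cyclotomic $\Z_p$-extension, with a division algebra and an integer $N$ chosen for $F_m$. The module $X_{\omega^{1-i}}(i-1)$ is the inverse limit of the groups $X(i-1)_{\Gal(F(\mu_{p^\infty})/F_m)}$ under surjective maps. It is finite if and only if their orders are bounded.
\end{proof}

\end{document}
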